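\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}
\def\bG{{\bf G}}
\def\bH{{\bf H}}
\def\bM{{\bf M}}
\def\bA{{\bf A}}
\def\cS{{\cal S}}
\def\cH{{\cal H}}
\def\cF{{\cal F}}
\def\cC{{\cal C}}
\def\cV{{\cal V}}
\def\eps{\varepsilon}
\def\cusp{{\rm cusp}}

\begin{document}

\title{A Classification of Relatively Cuspidal Representations over $p$-adic and Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
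\maketitle

\begin{abstract}
The irreducible subrepresentations of $C_c^\infty(G/H)$ are determined, with their multiplicities, when $G$ is a tame reductive $p$-adic group, $p$ is odd and prime to the order of the Weyl group, and $H$ is any unimodular algebraic subgroup. For symmetric spaces, this classifies the relatively supercuspidal representations in terms of distinguished supercuspidal representations of Levi subgroups and their normalizers. The same formula holds for symmetric spaces over finite fields.
\end{abstract}

\tableofcontents
\parskip=.1in

\section{Introduction}

We classify the relatively supercuspidal representations of tame $p$-adic groups. The classification takes the form of a multiplicity formula (Theorem \ref{main}), which is also valid over finite fields.

Let $\theta$ be an involution of a reductive $p$-adic group $G$. Hakim and Murnaghan \cite{HM} computed $\Hom_{G^\theta}(\pi,1)$ for tame supercuspidal $\pi$. Hakim \cite{Hak} then recast their answer so that it agrees with Lusztig's formula over finite fields \cite{Lus}.

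The supercuspidal representations, however, are only some of the building blocks for $G/G^\theta$. By the subrepresentation theorem of Kato and Takano \cite{KT1}, the building blocks are the \emph{relatively} supercuspidal representations. These are the ones that can be realized by functions on $G/G^\theta$ with compact support modulo the center. They are also the input to the Paley--Wiener theorem of \cite{DHS}.

Families of such representations were constructed by Kato and Takano \cite{KT2} and by Murnaghan \cite{Mur}, and Matringe \cite{Mat} proved a general existence theorem. Complete lists were obtained for some particular pairs by Cai and Fan \cite{CF} and by Yang \cite{Yan}, using homological methods. The examples suggested that relatively supercuspidal representations should come from distinguished supercuspidal representations by induction from $\theta$-stable parabolic subgroups. (See the introduction to \cite{Mat}.)

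We show that all of them do, and we determine which inducing data and which constituents occur. There are three conditions. The split center of the Levi subgroup must fix a point of the symmetric space. The affine Hecke algebra of the Bernstein block must act through one-dimensional representations. Finally, a modulus character attached to the fixed point must attain an upper bound given by the Hecke parameters. The involution plays no role in the $p$-adic proof, so $G^\theta$ may be replaced by any unimodular algebraic subgroup.

The proof is in \S\ref{sec:padic}. Its main step shows that a cusp form which transforms according to a type $(K,\tau)$ is supported on the $K$-orbits of the fixed points. This step was suggested by hyperbolic localization \cite{Bra} and by Casselman's canonical liftings \cite{Cas}. We rely heavily on the description of Hecke algebras by Adler, Fintzen, Mishra and Ohara \cite{AFMO1,AFMO2}, which extends work of Howlett and Lehrer \cite{HL} and Morris \cite{Mor}. Finite fields are treated in \S\ref{sec:finite}.

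The formula is proved for all depth zero blocks and, for odd $p$, all blocks with a Kim--Yu type. For the remaining blocks, we prove only that induction from the fixed points is exhaustive (Theorem \ref{exhaustion}). Nie \cite{Nie} has recently constructed types and covers for every block. We do not know whether they have all the properties listed in \S\ref{sec:types}.

\section{Statement of the classification}

\subsection{Cusp forms}

In the \emph{$p$-adic case}, $F$ is a finite extension of $\mathbb Q_p$. In the \emph{finite field case}, $F$ is a finite field of odd order. We fix a connected reductive $F$-group $\bG$ with center ${\bf Z}$. Groups of $F$-points are denoted by non-bold letters, and a subscript $x$ indicates the stabilizer of $x$. Representations are smooth and complex, and parabolic induction is normalized.

In the $p$-adic case, we fix:
\begin{itemize}
\item $\bH$ : an $F$-subgroup of $\bG$ such that $H$ is unimodular,
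\item $X$ : the space $G/H$,
\item $\eta$ : a finite-dimensional unitary representation of $H$,
\item $\cS$ : the representation of $G$ compactly induced from $\eta$.
\end{itemize}
We view $\cS$ as the space of smooth, compactly supported sections of a hermitian vector bundle on $X$. The fiber at $x$ is a representation $\eta_x$ of $G_x$. Integration over $X$ gives $\cS$ an invariant inner product. Let $\cS_\cusp$ be the sum of the irreducible subrepresentations of $\cS$.

The main example is the following. Let $X=\Theta$ be the conjugacy class under $G$ of an involution $\theta$, so that $H=G_\theta$. Let $\zeta$ be a unitary character of $ZG^\theta/G^\theta$, and induce it to $G_\theta$ to obtain $\eta$. If $\pi$ is irreducible with central character $\zeta$, then $\Hom_G(\pi,\cS)$ is the space of forms in $\Hom_{G^\theta}(\pi,1)$ whose matrix coefficients are compactly supported modulo $ZG^\theta$. We call $\pi$ \emph{relatively supercuspidal} if this space is nonzero. The unitarity of $\zeta$ can always be arranged by twisting $\pi$.

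In the finite field case, we always take $X=\Theta$, and $\eta$ is induced from the trivial character of $G^\theta$. Thus $\cS=\mathbb C[G/G^\theta]$. A parabolic $F$-subgroup ${\bf Q}$ is \emph{$\theta$-split} if it is opposite to $\theta({\bf Q})$. We let $\cS_\cusp$ consist of those $f$ such that
$$\sum_{u\in U_Q}(uf)(\theta)=0$$
for every $\theta\in\Theta$ and every proper $\theta$-split ${\bf Q}$, where ${\bf U}_Q$ is the unipotent radical.

In both cases, we wish to compute
$$\langle X,\pi\rangle^\cusp_G=\dim\Hom_G(\pi,\cS_\cusp)$$
for irreducible $\pi$. For general $H$, this may be infinite.

\subsection{Types}\label{sec:types}

Let $\bM$ be a Levi factor of a parabolic $F$-subgroup, and let $\bA$ be its maximal split central torus. The notation $P=MU$ always refers to a parabolic subgroup with Levi factor $M$, and $M\bar U$ is its opposite. The types we use come with the following data:
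\begin{itemize}
\item $(K_M,\tau_M)$ : a compact open subgroup of $M$ and an irreducible representation of it, forming a (super)cuspidal type of $M$,
\item $N$ : a subgroup of $N_G(\bM)$ that normalizes $K_M$ and the class of $\tau_M$, and contains $ZAK_M$ with finite index,
\item $\mathscr A$ : a Euclidean affine space under $X_*(\bA)\otimes\mathbb R$ on which $W=N/K_M$ acts,
\item $\mathscr D$ : a locally finite, $W$-stable set of hyperplanes in $\mathscr A$, each parallel to the kernel of a root of $\bA$,
\item $(K_c,\tau_c)$ : a type of $G$ for each chamber $c$ of $\mathscr D$, all for the same block,
\item $c_0$ : a base chamber, whose type is denoted $(K,\tau)$.
\end{itemize}
In the $p$-adic case, $N\cap M$ acts on $\mathscr A$ by the usual translations.

Let $E$ be the space of the contragredient $\tilde\tau_M$, with an invariant inner product. The convolution $*$-algebra $C_c^\infty(G,\End E)$ acts on $E\otimes V$ for every representation $V$ of $G$. Let $e_c$ be the function $\vol(K_c)^{-1}\tilde\tau_c$, extended by zero. It projects $E\otimes V$ onto
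$$V_c=(E\otimes V)^{K_c}=\Hom_{K_c}(\tau_c,V).$$
Put $\cH=e_{c_0}C_c^\infty(G,\End E)e_{c_0}$. Then $V\mapsto V_{c_0}$ is an equivalence between the block and the category of $\cH$-modules \cite{BK}.

We say $c'$ lies \emph{between} $c$ and $c''$ if no hyperplane in $\mathscr D$ separates $c'$ from both $c$ and $c''$. A hyperplane is \emph{relevant} if it separates two adjacent chambers $c,c'$ such that $e_ce_{c'}e_c\notin\mathbb Ce_c$. We use the following properties.

\begin{itemize}
\item[(T1)] For all $c$ and all $P=MU$, we have $K_c=(K_c\cap U)K_M(K_c\cap\bar U)$. The representation $\tau_c$ extends $\tau_M$ and is trivial on the two outer factors. Also, $nK_cn^{-1}=K_{nc}$ for $n\in N$.

\item[(T2)] If $c'$ lies between $c$ and $c''$, there is a $P=MU$ such that
$$K_c\cap U\supseteq K_{c'}\cap U\supseteq K_{c''}\cap U$$
and the reverse inclusions hold for $\bar U$.

\item[(T3)] We have $W=\Omega\ltimes W^\circ$, where $W^\circ$ acts faithfully on $\mathscr A$ as the group generated by the reflections $s_D$ in the relevant hyperplanes $D$. These hyperplanes cut out a region containing $c_0$, and $\Omega$ is its stabilizer. The reflections in the walls of this region form a finite set $S$ of Coxeter generators of $W^\circ$.

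\item[(T4)] The algebra $\cH$ has a basis $(T_w)_{w\in W}$, supported on the distinct double cosets $KwK$, that identifies it with the semidirect product of a twisted group algebra of $\Omega$ and a Hecke algebra of $(W^\circ,S)$ with real parameters $q_s>1$. In particular,
$$(T_s-q_s)(T_s+1)=0,\qquad T_\omega T_sT_\omega^{-1}=T_{\omega s\omega^{-1}}\qquad(s\in S,\ \omega\in\Omega).$$
\end{itemize}

In the $p$-adic case, these are the axioms and the structure theorem of \cite[\S3]{AFMO1}. They are established for the depth zero types of every $\bG$ in \cite[\S5]{AFMO1}, and for the types of Kim and Yu \cite{KY}, with $p$ odd, in \cite[\S4]{AFMO2}. Our $N$ is the product of $K_M$ and the group denoted there by $N(\rho_M)^\heartsuit_{[x_0]_M}$. By Fintzen's theorem \cite{Fin}, \emph{every} irreducible representation contains such a type when $\bG$ splits over a tamely ramified extension and $p$ is odd and prime to the order of the absolute Weyl group.

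In the finite field case, every Harish-Chandra series has such data, with the $K_c$ being parabolic subgroups. (See \S\ref{sec:HC}.)

\subsection{The representations $\pi(\eps,\rho)$}\label{sec:data}

If $n\in N$ has image $w$, then Schur's lemma shows that $T_w(n)$ is a positive multiple of a unitary operator $t(n)$ on $E$. Let $N^\circ$ be the preimage of $W^\circ$ in $N$. We check in Lemma \ref{walls} that $t|N^\circ$ is a representation. Its contragredient is an extension $\tau^+$ of $\tau_M$ to $N^\circ$. We rescale each $T_\omega$ by a positive constant to make it unitary.

\begin{definition}
A {\bf signed datum} is a pair $(\eps,\rho)$, where $\eps:W^\circ\to\{\pm1\}$ is a character, $\rho$ is an irreducible representation of the stabilizer $L$ of $\eps$ in $N$, and $\rho|N^\circ$ is a multiple of $\eps\tau^+$.
\end{definition}

Given a signed datum, let $\cH_\eps$ be the span of the $T_w$ with $w\in L/K_M$. By Lemma \ref{walls}, it acts on $\rho_M=(E\otimes\rho)^{K_M}$ by
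$$T_s\mapsto\begin{cases}q_s&\text{if }\eps(s)=1,\\ -1&\text{if }\eps(s)=-1,\end{cases}\qquad\qquad T_\omega\mapsto t(n)\otimes\rho(n),$$
where $n\in L$ represents $\omega$. Let $\pi(\eps,\rho)$ be the representation of $G$ that corresponds to $\cH\otimes_{\cH_\eps}\rho_M$.

By Clifford theory, this gives a bijection from the $N$-conjugacy classes of signed data to the irreducible representations $\pi$ in the block for which the $T_s$ commute with each other on $\pi_{c_0}$. These include the trivial and Steinberg representations. They include every irreducible representation in the block when $W^\circ$ is trivial. Proposition \ref{cuspsupport} locates $\pi(\eps,\rho)$ in an induced representation.

\subsection{The formula}

Let $Y$ be the set of points of $X$ fixed by $\bA$. When $X=\Theta$, these are the involutions that act trivially on $\bA$ modulo ${\bf Z}$. Such an involution preserves $M$ and every $P=MU$.

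For a relevant hyperplane $D$, put $q_D=q_s$, where $s\in S$ is conjugate to $s_D$. Define
$$b_\eps(c,c')=\prod_D q_D^{\,\eps(s_D)/2},$$
where the product is over the relevant hyperplanes that separate $c$ from $c'$. If $g$ normalizes a group $J$, let $\delta_J(g)$ be the factor by which conjugation by $g$ multiplies volumes in $J$. Let $A_0$ be the subgroup of finite index in $A$ that fixes every character $\eps$.

In the $p$-adic case, let $Y_\eps$ be the set of $y\in Y$ such that
\begin{equation}\label{balp}
\delta_U(a)^{1/2}\,\delta_{U_y}(a)^{-1}=b_\eps(c,ac)
\end{equation}
for all $c$, all $P=MU$, and all $a\in A_0$ that contract $U$. (The last condition means that $a^jua^{-j}\to1$ for $u\in U$.) In the finite field case, let $Y_\eps$ be the set of $y\in Y$ such that
\begin{equation}\label{balf}
|U|^{-1/2}\,|U_y|=b_\eps(c,-c)
\end{equation}
for all $c$, where $K_c=MU$. In both cases, $Y_\eps$ is stable under $M$ and $L$.

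\begin{theorem}\label{main}
Suppose the type $(K,\tau)$ is as in \S\ref{sec:types}.
\begin{itemize}
\item[{\rm(1)}] If $\pi$ is irreducible, contains $\tau$, and satisfies $\langle X,\pi\rangle^\cusp_G\ne0$, then $\pi\cong\pi(\eps,\rho)$ for a signed datum $(\eps,\rho)$.
\item[{\rm(2)}] For every signed datum,
$$\langle X,\pi(\eps,\rho)\rangle^\cusp_G=\sum_{y\in L\backslash Y_\eps}\dim\Hom_{L_y}(\rho,\eta_y).$$
\item[{\rm(3)}] If $y\in Y$ and $\Hom_{L_y}(\rho,\eta_y)\ne0$, then the left side of \eqref{balp} or \eqref{balf} never exceeds the right side.
\end{itemize}
\end{theorem}

Suppose $X=\Theta$. In the $p$-adic case, take $\zeta$ to be the common central character of $\rho$ and $\pi(\eps,\rho)$. Since $G^\theta$ is normal in $G_\theta$, Mackey's formula turns (2) into
$$\langle\Theta,\pi(\eps,\rho)\rangle^\cusp_G=\sum_{\vartheta\in L\backslash Y_\eps}{\rm m}_L(\vartheta)\,\dim\Hom_{L^\theta}(\rho,1),$$
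where $\theta\in\vartheta$ and ${\rm m}_L(\vartheta)=[G_\theta:G^\theta L_\theta]$.

When $M=G$, this is the sum that is evaluated in \cite{HM} and \cite{Hak}. In general, $\Hom_{L^\theta}(\rho,1)$ is the space of invariants of a finite group in $\Hom_{(L\cap M)^\theta}(\rho,1)$, and the latter space is of the kind studied in those papers, with $M$ in place of $G$.

Our second result does not use types.

\begin{theorem}\label{exhaustion}
In the $p$-adic case, let $\bG$ and $p$ be arbitrary, and let $\pi$ be an irreducible subrepresentation of $\cS$. Then there exist $P=MU$, a point $y\in X$ fixed by the split center of $M$, and an irreducible supercuspidal representation $\sigma$ of $M$ such that
$$\pi\hookrightarrow\Ind_P^G\sigma\qquad\text{and}\qquad\Hom_{M_y}\big(\sigma,\ \eta_y\otimes\delta_U^{1/2}\delta_{U_y}^{-1}\big)\ne0.$$
\end{theorem}

\section{$p$-adic cusp forms}\label{sec:padic}

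The arguments in \S\S\ref{sec:outline}--\ref{sec:near} apply to both cases. Over a finite field, all measures are counting measures.

\subsection{From $X$ to the fixed point set}\label{sec:outline}

For a representation $V$ of $N$ and $w=nK_M$, the operator $t(n)\otimes n$ on $(E\otimes V)^{K_M}$ depends only on $w$. We call it $t_w$.

Let $\cS(Y)$ be the space of restrictions to $Y$ of elements of $\cS$, and put
$$\cF=(E\otimes\cS(Y))^{K_M}.$$
Let $\cF_\eps$ consist of those $\varphi\in\cF$ with $t_w\varphi=\eps(w)\varphi$ for all $w\in W^\circ$. Let $\cC_\eps$ consist of the elements of $\cF_\eps$ supported in $Y_\eps$, and let $\cC=\bigoplus_\eps\cC_\eps$.

Most of this section is devoted to the following result.

\begin{proposition}\label{summary}
For each chamber $c$, there is an isomorphism $i_c$ from $\cF$ onto the space of elements of $\cS_c$ supported in $K_cY$, with the following properties.
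\begin{itemize}
\item[{\rm(1)}] The space $i_{c_0}\cC$ is an $\cH$-submodule of $\cS_{c_0}$. Transported to $\cC$, the operator $T_\omega$ becomes $t_\omega$, and $T_s$ acts on $\cC_\eps$ by $q_s$ or $-1$ according as $\eps(s)=1$ or $-1$.
\item[{\rm(2)}] Let $\pi\subseteq\cS$ be irreducible and contain $\tau$. Then $\pi_{c_0}\subseteq i_{c_0}\cC$ if and only if $\pi_c\subseteq i_c\cF$ for all $c$.
\item[{\rm(3)}] The conditions in {\rm(2)} hold if and only if $\pi\subseteq\cS_\cusp$.
\end{itemize}
\end{proposition}

Let us first deduce parts (1) and (2) of Theorem \ref{main}. The proposition gives
$$\Hom_G(\pi,\cS_\cusp)=\Hom_{\cH}(\pi_{c_0},\cC).$$
The $T_s$ commute on $\cC$, which proves part (1).

For $\pi=\pi(\eps,\rho)$, the right side is $\Hom_{\cH_\eps}(\rho_M,\cC_\eps)$. This is the space of linear maps $\rho_M\to(E\otimes\cS(Y_\eps))^{K_M}$ that commute with $t_w$ for all $w\in L/K_M$. Since $\rho|K_M$ is a multiple of $\tau_M$, it equals $\Hom_L(\rho,\cS(Y_\eps))$. The $L$-orbits in $Y$ are compact, and Lemma \ref{fixed} shows that they are open. Hence
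$$\cS(Y_\eps)=\bigoplus_{y\in L\backslash Y_\eps}\Ind_{L_y}^L\eta_y,$$
and part (2) follows from Frobenius reciprocity. Part (3) is proved after Lemma \ref{bound}.

\subsection{Fixed points and indices}\label{sec:fixed}

We begin by realizing $X$ as the orbit of a vector in a finite-dimensional algebraic representation $\mathbb V$ of $\bG$ over $F$. For $X=\Theta$, this is possible because $\Theta$ is the orbit of $1$ in the affine variety $\bG_{\rm ad}$ under $\theta$-twisted conjugation.

In the general $p$-adic case, it suffices to recall why $\bG/\bH$ is quasi-affine. Unimodularity implies that $\bH$ fixes a tensor power of a generator of $\bigwedge^{\rm top}{\rm Lie}(\bH)$. Let $\bH'$ be the stabilizer of this tensor. Then $\bG/\bH'$ is quasi-affine. Since $\bH'$ normalizes $\bH^\circ$, the map $\bG/\bH^\circ\to\bG/\bH'$ is affine. So $\bG/\bH^\circ$ and its finite quotient $\bG/\bH$ are quasi-affine.

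Given $P=MU$, choose a cocharacter $\lambda$ of $\bA$ that is positive on the roots in $U$ and is not orthogonal to any nonzero weight of $\bA$ in $\mathbb V$. Write
$$\mathbb V=\mathbb V_-\oplus\mathbb V_0\oplus\mathbb V_+$$
according to the sign of the weights of $\lambda$. Then $Y=X\cap\mathbb V_0$. The group $MU$ preserves $\mathbb V_{\ge0}=\mathbb V_0\oplus\mathbb V_+$, and $M\bar U$ preserves $\mathbb V_{\le0}=\mathbb V_-\oplus\mathbb V_0$. For $y\in Y$, we have $Uy\subseteq y+\mathbb V_+$ and $\bar Uy\subseteq y+\mathbb V_-$.

\begin{lemma}\label{fixed}\leavevmode
\begin{itemize}
\item[{\rm(1)}] Suppose $g=um\bar u\in UM\bar U$, and suppose $y$ and $gy$ lie in $Y$. Then $\bar u$ fixes $y$ and $u$ fixes $my$. Moreover, $g$ and $m$ induce the same map $\eta_y\to\eta_{my}$.
\item[{\rm(2)}] For $y\in Y$, we have $K_cy\cap Y=K_My$.
\item[{\rm(3)}] $K_cY\cap K_{c'}Y=(K_c\cap K_{c'})Y$.
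\end{itemize}
\end{lemma}

\begin{proof}
The vector $u^{-1}gy=m\bar uy$ lies in both $gy+\mathbb V_+$ and $my+\mathbb V_-$. So it equals both $gy$ and $my$.

To finish (1), we must show that $U_y$ acts trivially on $\eta_y$ for all $U$ and all $y\in Y$. In the $p$-adic case, the kernel of $\eta_y$ is open and normal in $G_y$, and $G_y$ contains an element of $A$ that contracts $U_y$. In the finite field case, if $u\in U_\theta$ then $u\theta(u)^{-1}\in U\cap Z=1$, and $G^\theta$ acts trivially on $\eta_\theta$.

Part (2) follows from (1) and (T1).

For (3), apply (T2) with $c''=c'$. This gives a $P$ such that
$$K_cK_{c'}=(K_c\cap U)K_M(K_{c'}\cap\bar U).$$
Suppose $ky=k'y'$ with $k\in K_c$, $k'\in K_{c'}$ and $y,y'\in Y$. Write $k^{-1}k'=um\bar u$ accordingly. By (1), $u$ fixes $y$. So $ky=kuy$, and $ku=k'\bar u^{-1}m^{-1}$ lies in $K_c\cap K_{c'}$.
\end{proof}

Define
$$d(c,c')=\frac{\big(\vol(K_c)\vol(K_{c'})\big)^{1/2}}{\vol(K_c\cap K_{c'})}.$$
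For $y\in Y$, define $d_y(c,c')$ in the same way, using the subgroups $K_c\cap G_y$ and $K_{c'}\cap G_y$ of $G_y$. Put
$$\kappa_{c,c'}(y)=d_y(c,c')\,d(c,c')^{-1/2}.$$
This is a positive function on $Y$. It is symmetric in $c$ and $c'$, and $\kappa_{nc,nc'}(ny)=\kappa_{c,c'}(y)$ for $n\in N$.

\begin{lemma}\label{indices}
If $c'$ lies between $c$ and $c''$, then
$$d(c,c'')=d(c,c')\,d(c',c'')\qquad\text{and}\qquad\kappa_{c,c''}=\kappa_{c,c'}\,\kappa_{c',c''}.$$
The left sides of \eqref{balp} and \eqref{balf} are $\kappa_{c,ac}(y)$ and $\kappa_{c,-c}(y)$, respectively.
\end{lemma}

\begin{proof}
Choose $P$ as in (T2). By (T1),
$$d(c,c')^2=[K_c\cap U:K_{c'}\cap U]\,[K_{c'}\cap\bar U:K_c\cap\bar U],$$
and likewise for the other two pairs. By Lemma \ref{fixed}(1), an element of $K_c$ fixes $y$ only if its three factors do. So the same formula holds for $d_y$, with $U_y$ and $\bar U_y$ in place of $U$ and $\bar U$. This proves the first assertion.

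If $a$ contracts $U$, then the parabolic subgroup that (T2) provides for the pair $(c,ac)$ must be $MU$. Since $G$ and $G_y$ are unimodular, conjugation by $a$ preserves their volumes. Hence $d(c,ac)=\delta_U(a)^{-1}$ and $d_y(c,ac)=\delta_{U_y}(a)^{-1}$.

In the finite field case, $d(c,-c)=|U|$ and $d_\theta(c,-c)=|U^\theta|$. Here we use that $U^\theta$ and $\bar U^\theta$ are the unipotent radicals of opposite parabolic subgroups of $(\bG^\theta)^\circ(F)$.
\end{proof}

\subsection{Crossing walls}

The two lemmas in this section are close to results in \cite[\S3]{AFMO1}. We include proofs because the normalizations matter. Put
$$I_{c,c'}=d(c,c')^{1/2}\,e_ce_{c'}.$$
This element maps $V_{c'}$ to $V_c$. We have $I_{c,c'}^*=I_{c',c}$ and $t_wI_{c,c'}=I_{wc,wc'}t_w$.

The linear form $\Tr(\Phi)={\rm tr}\,\Phi(1)$ is a trace on $C_c^\infty(G,\End E)$. By (T1), $\tau_c$ and $\tau_{c'}$ agree on $K_c\cap K_{c'}$. So $(e_ce_{c'})(1)$ is a positive scalar, and computing it gives
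\begin{equation}\label{trace}
\Tr(I_{c,c'}I_{c',c})=\big(\Tr(e_c)\Tr(e_{c'})\big)^{1/2}.
\end{equation}

\begin{lemma}\label{transitive}
We have $I_{c,c'}I_{c',c''}=I_{c,c''}$ unless some relevant hyperplane separates $c'$ from both $c$ and $c''$.
\end{lemma}

\begin{proof}
Suppose first that $c'$ lies between $c$ and $c''$, and take $P$ as in (T2). Factor $e_{c'}$ into the projectors attached to $K_{c'}\cap U$, $K_M$ and $K_{c'}\cap\bar U$. The first two are absorbed by $e_c$ and the third by $e_{c''}$. So $e_ce_{c'}e_{c''}=e_ce_{c''}$, and Lemma \ref{indices} gives the identity.

Next, let $c$ and $c'$ be adjacent across an irrelevant hyperplane. Then $I_{c,c'}I_{c',c}=ze_c$ and $I_{c',c}I_{c,c'}=z'e_{c'}$ for some scalars $z,z'$. Associativity gives $z=z'$, and then \eqref{trace} gives $z=1$.

In general, we use induction on the number of hyperplanes separating $c$ and $c'$. Choose $c_1$ between $c$ and $c'$ and adjacent to $c'$, across a hyperplane $D$. If $D$ does not separate $c'$ from $c''$, then $I_{c_1,c'}I_{c',c''}=I_{c_1,c''}$ by the first case. Otherwise, $D$ is irrelevant and $I_{c',c''}=I_{c',c_1}I_{c_1,c''}$, so the second case gives the same identity. Therefore
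$$I_{c,c'}I_{c',c''}=I_{c,c_1}I_{c_1,c'}I_{c',c''}=I_{c,c_1}I_{c_1,c''},$$
and the induction hypothesis applies to $(c,c_1,c'')$.
\end{proof}

\begin{lemma}\label{walls}\leavevmode
\begin{itemize}
\item[{\rm(1)}] $T_\omega=I_{c_0,\omega c_0}t_\omega$ and $T_s=q_s^{1/2}I_{c_0,sc_0}t_s$.
\item[{\rm(2)}] The restriction $t|N^\circ$ is a representation, and $t_\omega t_st_\omega^{-1}=t_{\omega s\omega^{-1}}$. The $t_\omega$ and the $T_\omega$ multiply according to the same cocycle.
\item[{\rm(3)}] Let $c$ and $c'$ be adjacent across $D$. If $D$ is irrelevant, then $I_{c',c}I_{c,c'}=e_{c'}$. If $D$ is relevant, then $c'=s_Dc$, and $B=I_{c,c'}t_{s_D}$ is self-adjoint and satisfies
$$(B-q_D^{1/2}e_c)(B+q_D^{-1/2}e_c)=0.$$
\item[{\rm(4)}] The map $I_{c,c'}:V_{c'}\to V_c$ is bijective for all $c$, $c'$ and $V$.
\end{itemize}
\end{lemma}

\begin{proof}
Comparing values at a representative of $w$, we see that $T_w$ is a positive multiple of $I_{c_0,wc_0}t_w$. When $w\in\Omega$, the latter is unitary by Lemma \ref{transitive}, so the multiple is $1$.

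Write $T_s=rI_{c_0,sc_0}t_s$. The adjoint $T_s^*=rI_{c_0,sc_0}t_s^{-1}$ is a scalar multiple of $T_s$ and satisfies the same quadratic equation. Since $q_s\ne1$, the scalar is $1$. So $T_s$ is self-adjoint and $t_s^2=1$. Now $T_s^2=r^2I_{c_0,sc_0}I_{sc_0,c_0}$. Taking traces and using \eqref{trace}, we get $r^2=q_s$. This proves (1).

Extend the length function of $W^\circ$ to $W$ by giving $\Omega$ length zero. When the lengths of $w$ and $w'$ add, Lemma \ref{transitive} gives
$$(I_{c_0,wc_0}t_w)(I_{c_0,w'c_0}t_{w'})=I_{c_0,ww'c_0}\,t_wt_{w'}.$$
So the braid relations, and the relations involving $\Omega$, pass from the $T_w$ to the $t_w$. Together with $t_s^2=1$, this proves (2).

The irrelevant case of (3) is contained in Lemma \ref{transitive}. If $D$ is relevant, then $s_D$ preserves $\mathscr D$ and fixes the common face of $c$ and $c'$, so $c'=s_Dc$. After conjugating by some $t_w$ with $w\in W^\circ$, we may assume that no relevant hyperplane separates $c$ from $c_0$. Then $s_D=s$ lies in $S$, and
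$$B=I_{c,c_0}\,(q_s^{-1/2}T_s)\,I_{c_0,c}$$
by Lemma \ref{transitive}. This proves (3).

Finally, (3) gives (4) for adjacent chambers, and the general case follows by factoring along a minimal gallery.
\end{proof}

\subsection{Sections supported near the fixed points}\label{sec:near}

By Lemma \ref{fixed}(2), $\cF$ consists of the $K_M$-invariant sections over $Y$ that are supported on finitely many $K_M$-orbits. Give it the inner product
$$\langle\varphi,\psi\rangle=\sum_{y\in K_M\backslash Y}\langle\varphi(y),\psi(y)\rangle.$$
For $\varphi\in\cF$, let $i_c\varphi$ vanish outside $K_cY$, and put
$$(i_c\varphi)(ky)=\vol(K_cy)^{-1/2}\,(\tilde\tau_c(k)\otimes k)\,\varphi(y)\qquad(k\in K_c,\ y\in Y).$$
Lemma \ref{fixed}(1) shows that this is well defined. Thus $i_c$ is an isometry from $\cF$ onto the space of elements of $\cS_c$ supported in $K_cY$. It satisfies $t_wi_c=i_{wc}t_w$.

\begin{lemma}\label{compression}
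The orthogonal projection of $I_{c,c'}i_{c'}\varphi$ onto $i_c\cF$ is $i_c(\kappa_{c,c'}\varphi)$.
\end{lemma}

\begin{proof}
Let $J=K_c\cap K_{c'}$ and $\psi\in\cF$. The pointwise inner product of $i_{c'}\varphi$ and $i_c\psi$ is $J$-invariant. By Lemma \ref{fixed}, it is supported on the disjoint union of the orbits $Jy$ with $y\in K_M\backslash Y$. Therefore
$$\langle I_{c,c'}i_{c'}\varphi,i_c\psi\rangle=d(c,c')^{1/2}\sum_{y\in K_M\backslash Y}\frac{\vol(Jy)}{\big(\vol(K_cy)\vol(K_{c'}y)\big)^{1/2}}\,\langle\varphi(y),\psi(y)\rangle.$$
The volume of an orbit is the volume of the group divided by that of the stabilizer. So the fraction equals $d_y(c,c')/d(c,c')$.
\end{proof}

\begin{lemma}\label{bound}
Let $\varphi\in\cF_\eps$. Then $\kappa_{c,c'}\le b_\eps(c,c')$ on $\supp\varphi$ for all $c,c'$. If $c$ and $c'$ are adjacent and equality holds throughout $\supp\varphi$, then
\begin{equation}\label{eigen}
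I_{c,c'}i_{c'}\varphi=b_\eps(c,c')\,i_c\varphi.
\end{equation}
\end{lemma}

\begin{proof}
Both sides of the inequality are multiplicative along minimal galleries, so we may assume that $c$ and $c'$ are adjacent across a hyperplane $D$. Let $r$ be a value of $\kappa_{c,c'}$ on $\supp\varphi$. Let $\psi$ agree with $\varphi$ where $\kappa_{c,c'}=r$ and vanish elsewhere.

If $D$ is irrelevant, then $I_{c,c'}$ is an isometry on $\cS_{c'}$. The projection of $I_{c,c'}i_{c'}\psi$ is $r\,i_c\psi$. Hence $r\le1$, and if $r=1$ then the vector equals its projection.

If $D$ is relevant, then $\kappa_{c,c'}$ is invariant under $s_D$, so $t_{s_D}\psi=\eps(s_D)\psi$. With $B$ as in Lemma \ref{walls}(3), we obtain
$$Bi_c\psi=\eps(s_D)\,I_{c,c'}i_{c'}\psi,\qquad\langle Bi_c\psi,i_c\psi\rangle=\eps(s_D)\,r\,\langle\psi,\psi\rangle.$$
Now $\cS_c$ is the orthogonal sum of the eigenspaces of $B$ for $q_D^{1/2}$ and $-q_D^{-1/2}$. So $\eps(s_D)r$ lies between these two numbers, and hence $r\le q_D^{\eps(s_D)/2}$. If equality holds, then $i_c\psi$ lies in the corresponding eigenspace, which gives \eqref{eigen}.
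\end{proof}

If $\Hom_{L_y}(\rho,\eta_y)\ne0$, then Frobenius reciprocity provides an element of $\cF_\eps$ that does not vanish at $y$. So Lemmas \ref{indices} and \ref{bound} prove Theorem \ref{main}(3).

\begin{lemma}\label{sufficient}
If $\varphi\in\cC_\eps$, then \eqref{eigen} holds for all $c$ and $c'$.
\end{lemma}

\begin{proof}
By Lemma \ref{transitive}, we may assume that $c$ and $c'$ are adjacent across some $D$. In the $p$-adic case, choose $a\in A_0$ that contracts some $U$ and moves $c$ to the other side of $D$, and put $c''=ac$. In the finite field case, put $c''=-c$. Then $c'$ lies between $c$ and $c''$.

Since $\supp\varphi\subseteq Y_\eps$, Lemma \ref{indices} gives
$$\kappa_{c,c'}\,\kappa_{c',c''}=\kappa_{c,c''}=b_\eps(c,c'')=b_\eps(c,c')\,b_\eps(c',c'')$$
on $\supp\varphi$. By Lemma \ref{bound}, each factor on the left is at most the corresponding factor on the right. So $\kappa_{c,c'}=b_\eps(c,c')$ on $\supp\varphi$, and the same lemma gives \eqref{eigen}.
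\end{proof}

The operator $t_\omega$ carries $\cC_\eps$ to $\cC_{\omega\eps}$. So Lemmas \ref{sufficient} and \ref{walls}(1) prove Proposition \ref{summary}(1). Since $\pi_c=I_{c,c_0}\pi_{c_0}$, Lemma \ref{sufficient} also proves one implication in Proposition \ref{summary}(2). The next lemma is the other implication.

\begin{lemma}
Let $\pi\subseteq\cS$ be irreducible. If $\pi_c\subseteq i_c\cF$ for all $c$, then $\pi_{c_0}\subseteq i_{c_0}\cC$.
\end{lemma}

\begin{proof}
Write $\pi_c=i_c\cV_c$. By Lemma \ref{compression},
\begin{equation}\label{exact}
I_{c,c'}i_{c'}\varphi=i_c(\kappa_{c,c'}\varphi)\qquad(\varphi\in\cV_{c'}).
\end{equation}
So $T_s$ acts on $\cV_{c_0}$ as $q_s^{1/2}\kappa_st_s$, where $\kappa_s=\kappa_{c_0,sc_0}$. Multiplication by $\kappa_s$ commutes with $t_s$, and thus $T_s^2$ acts as $q_s\kappa_s^2$. The quadratic relation becomes
$$(q_s-1)\,T_s=q_s(\kappa_s^2-1).$$
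In other words, each $T_s$ acts as multiplication by a function on $Y$. In particular, the $T_s$ commute, and $\cV_{c_0}$ is spanned by their common eigenvectors.

Let $\varphi$ be a common eigenvector. By the braid relations, there is a character $\eps$ of $W^\circ$ such that
$$\kappa_st_s\varphi=\eps(s)\,q_s^{\eps(s)/2}\varphi\qquad(s\in S).$$
Applying $\kappa_st_s$ twice shows that $\kappa_s=q_s^{\eps(s)/2}$ on $\supp\varphi$. Hence $t_s\varphi=\eps(s)\varphi$, that is, $\varphi\in\cF_\eps$.

Suppose we know that $\varphi\in\cV_c$, and let $c'$ be adjacent to $c$ across $D$. We claim that $\kappa=\kappa_{c,c'}$ equals $b_\eps(c,c')$ on $\supp\varphi$. If $D$ is irrelevant, then \eqref{exact} gives $\|\kappa\varphi\|=\|\varphi\|$, while $\kappa\le1$ on $\supp\varphi$. If $D$ is relevant, then $B$ acts on $\cV_c$ as $\kappa t_{s_D}$. Its quadratic equation gives
$$\big(\eps(s_D)\kappa-q_D^{1/2}\big)\big(\eps(s_D)\kappa+q_D^{-1/2}\big)\varphi=0,$$
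and $\kappa$ is positive. In either case the claim follows. Equation \eqref{exact} then shows that $\varphi\in\cV_{c'}$.

By induction, the claim holds for all pairs of adjacent chambers. By Lemma \ref{indices}, it holds for all pairs, and so $\supp\varphi\subseteq Y_\eps$.
\end{proof}

\subsection{The support of a cusp form}

For the rest of \S\ref{sec:padic}, $F$ is $p$-adic. The following lemma is Proposition \ref{summary}(3), and it completes the proof of Theorem \ref{main} in this case.

\begin{lemma}\label{support}
If $\pi\subseteq\cS$ is irreducible, then every element of $\pi_c$ is supported in $K_cY$.
\end{lemma}

\begin{proof}
The space $\pi_c$ is finite-dimensional, so the union $C$ of the supports of its elements is compact. It is also $K_c$-stable. Fix $P$ and $\lambda$ as in \S\ref{sec:fixed}, and let $a$ be the value of $\lambda$ at a uniformizer. By Lemma \ref{walls}(4), the operator $I_{c,a^jc}t_{a^j}$ maps $\pi_c$ onto itself. Hence
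$$C\subseteq K_c\,a^jC\qquad(j\in\mathbb Z).$$

Let $x\in C$, and choose $k_j\in K_c$ with $k_jx\in a^jC$. Since $C$ is bounded in $\mathbb V$, the component of $k_jx$ in $\mathbb V_+$ tends to zero as $j\to+\infty$. Taking a limit point of the $k_j$, we get $k\in K_c$ with $kx\in\mathbb V_{\le0}$. Letting $j\to-\infty$, we get $k'\in K_c$ with $k'x\in\mathbb V_{\ge0}$.

Write $k'k^{-1}=um\bar u$ as in (T1). Then
$$m\bar ukx=u^{-1}k'x\in\mathbb V_{\le0}\cap\mathbb V_{\ge0}=\mathbb V_0.$$
So $K_cx$ meets $Y$.
\end{proof}

\subsection{Supercuspidal supports}

Let $(\eps,\rho)$ be a signed datum and fix $P=MU$. If $m,m'\in L\cap M$ contract $U$, then $mc_0$ lies between $c_0$ and $mm'c_0$. So $m\mapsto b_\eps(c_0,mc_0)$ is multiplicative on such elements. It extends uniquely to a positive character $\nu_{\eps,P}$ of $M$.

\begin{proposition}\label{cuspsupport}
There is an irreducible supercuspidal representation $\sigma$ of $M$ that contains a constituent of $\rho|(L\cap M)$ and satisfies
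$$\pi(\eps,\rho)\hookrightarrow\Ind_P^G(\sigma\otimes\nu_{\eps,P}).$$
\end{proposition}

\begin{proof}
Let $\pi=\pi(\eps,\rho)$, and let $r_P\pi$ be its normalized Jacquet module. Since $(K,\tau)$ is a cover of $(K_M,\tau_M)$, the natural map $\pi_{c_0}\to(E\otimes r_P\pi)^{K_M}$ is bijective \cite[Theorem 7.9]{BK}.

Suppose $m\in L\cap M$ contracts $U$. Then $e_{c_0}$ acts on $\pi_{mc_0}$ by averaging over $K\cap U$, and $d(c_0,mc_0)=\delta_U(m)^{-1}$. So the bijection carries $I_{c_0,mc_0}t_m$ to $t_m$. On the other hand, Lemma \ref{walls} shows that $I_{c_0,mc_0}t_m$ acts on the subspace $\rho_M$ of $\pi_{c_0}$ as $\nu_{\eps,P}(m)\,t(m)\otimes\rho(m)$.

Such elements $m$ generate $L\cap M$. Therefore $\rho\otimes\nu_{\eps,P}$ embeds in $r_P\pi$ as a representation of $L\cap M$. Every irreducible subquotient of the supercuspidal representation $r_P\pi$ is also a quotient, so Frobenius reciprocity finishes the proof.
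\end{proof}

We now prove Theorem \ref{exhaustion}, using canonical liftings in place of types. Note that Lemma \ref{fixed}(1) does not involve types.

\begin{proof}[Proof of Theorem \ref{exhaustion}]
Choose $P=MU$ such that $r_P\pi$ is nonzero and supercuspidal, and let $Y$ be the set of fixed points of the split center of $M$. For $y\in Y$, the unipotent orbit $Uy$ is closed. So we may define
$$\ell_y(f)=\int_{U/U_y}u^{-1}f(uy)\,du\qquad(f\in\pi).$$
This gives an $M_y$-equivariant map $r_P\pi\to\eta_y\otimes\delta_U^{1/2}\delta_{U_y}^{-1}$. It suffices to show that the common kernel $\mathcal N$ of these maps is zero. Indeed, we may then take $\sigma$ to be any irreducible subrepresentation of $r_P\pi$, since it is also a quotient.

Suppose $\mathcal N\ne0$. Choose a compact open subgroup $J$ with an Iwahori factorization $J=J_UJ_MJ_{\bar U}$ such that $\mathcal N^{J_M}\ne0$. Let $a$ be as in Lemma \ref{support}, replaced by a power if necessary, and let $z$ be the operator on $\pi^J$ given by applying $a$ and then averaging over $J$. By \cite[\S4.1]{Cas}, the space $\bigcap_jz^j\pi^J$ maps isomorphically onto $(r_P\pi)^{J_M}$, and $z$ corresponds to a nonzero multiple of $a$. The preimage $\cV$ of $\mathcal N^{J_M}$ in this space therefore satisfies $z\cV=\cV$.

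Let $C$ be the union of the supports of the elements of $\cV$. It is compact and nonempty, and $C\subseteq Ja^jC$ for $j\ge0$. The argument of Lemma \ref{support} gives $C=J_UC^-$, where $C^-=C\cap\mathbb V_{\le0}$. Hence $C\subseteq Ja^jC^-$, and there are points $x_j\in C^-$ with $a^jx_j\in C$. The component of $x_j$ in $\mathbb V_-$ tends to zero, so the $x_j$ have a limit point $y\in C\cap Y$.

Choose $f\in\cV$ with $f(y)\ne0$. Since $Uy\cap\mathbb V_{\le0}=\{y\}$, we have $Uy\cap C=J_Uy$. So $\ell_y(f)$ is a positive multiple of $f(y)$. This contradicts the definition of $\cV$.
\end{proof}

\subsection{Examples}

For a Galois involution, $\delta_U=\delta_{U^\theta}^2$ on $A$ whenever $\theta\in Y$. So Theorem \ref{exhaustion} shows, for every $p$, that a relatively supercuspidal representation with unitary central character is a summand of a representation induced from a unitary supercuspidal one. In Theorem \ref{main}, the set $Y_\eps$ is then either all of $Y$ or empty.

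The next two results illustrate the role of the signs.

\begin{corollary}
Let $\bG$ be split, simply connected and almost simple, and let $\bH$ be a connected reductive subgroup. Then $C_c^\infty(G/H)$ has an irreducible subrepresentation with Iwahori-fixed vectors if and only if $\bH$ is $\bG$, or a split maximal torus, or the subgroup generated by such a torus and its long root groups. In each case, there is exactly one such subrepresentation.
\end{corollary}

\begin{proof}
Here $M=A$ is a split maximal torus, $L=N=N_G(A)$, $W=W^\circ$ and $\rho=\eps$. If $Y$ is nonempty, we may assume $A\subseteq H$. The maximal split tori of $H$ are conjugate, so $Y=N/N_H(A)$. The multiplicity is therefore $1$ if $\eps$ is trivial on $N_H(A)$ and \eqref{balp} holds, and it is $0$ otherwise.

When $\eps$ is trivial on $A$, the value $\eps(s_\alpha)$ depends only on the length of the root $\alpha$. Put $e(\alpha)=1$ if $\alpha$ is a root of $\bH$, and $e(\alpha)=-1$ otherwise. Then \eqref{balp} says that
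$$\sum_{\alpha>0}\big(e(\alpha)-\eps(s_\alpha)\big)\alpha=0$$
for every positive system. Comparing adjacent positive systems, we see that this means $e(\alpha)=\eps(s_\alpha)$ for all $\alpha$. In that case, $\eps$ is automatically trivial on $N_H(A)$. Finally, when there are two root lengths, the short roots do not form a closed subsystem.
\end{proof}

The representations that occur are the trivial representation, the Steinberg representation, and one of the other representations that Borel \cite{Bor} attached to characters of the Iwahori--Hecke algebra.

If $\sigma_1$ is a unitary supercuspidal representation of ${\rm GL}_m(F)$, let ${\rm St}(\sigma_1)$ be the irreducible subrepresentation of the representation of ${\rm GL}_{2m}(F)$ induced from $\sigma_1|\det|^{1/2}\otimes\sigma_1|\det|^{-1/2}$.

\begin{corollary}
Let $G={\rm GL}_n(F)$ with $p>n\ge2$, and let $G^\theta$ be an orthogonal group. Let $\pi$ be irreducible and not supercuspidal, with unitary central character. Then $\pi$ is relatively supercuspidal if and only if $n=2m$, the quadratic form is split, and $\pi\cong{\rm St}(\sigma_1)$ with $\sigma_1(-1)=-1$.
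\end{corollary}

\begin{proof}
Suppose the center of a proper Levi subgroup $M$ acts by similitudes. Then $M$ has two blocks and both are totally isotropic. So we may assume that $M={\rm GL}_m(F)^2$ and that the form has matrix $w=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Then $Y$ is one $M$-orbit, $M^\theta=\{(g,{}^tg^{-1})\}$, and $U^\theta$ is the space of alternating matrices.

By the theorem of Gelfand and Kazhdan, $g\mapsto{}^tg^{-1}$ carries an irreducible representation to its contragredient. Since $\delta_U^{1/2}\delta_{U^\theta}^{-1}=|\det g|$ on $M^\theta$, Theorem \ref{exhaustion} shows that only the representations ${\rm St}(\sigma_1)$ can occur. The representation $\sigma=\sigma_1\otimes\sigma_1$ has an $M^\theta$-invariant form $\ell$, unique up to scalars.

For this block, $\cH$ is an Iwahori--Hecke algebra of type ${\rm GL}_2$. We have ${\rm St}(\sigma_1)=\pi(\eps,\rho)$, where $\eps$ is $-1$ on every reflection and $L=N$. By Proposition \ref{cuspsupport}, $\rho$ induces one of the two extensions of $\sigma$ to $N_G(M)$. Call it $\sigma^-$. For $a={\rm diag}(x,1)$ with $|x|<1$, both sides of \eqref{balp} equal $|x|^{m/2}$, so $Y_\eps=Y$. By Theorem \ref{main} and Mackey's formula, ${\rm St}(\sigma_1)$ is relatively supercuspidal exactly when $\sigma^-(w)$ fixes $\ell$.

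To compute this sign, consider the symplectic group of $w'={\rm diag}(1,-1)w$. It contains $w'$ and meets $M$ in the same subgroup $M^\theta$. For this group, the left side of \eqref{balp} is $|x|^{-m/2}$, which exceeds the right side. So Theorem \ref{main}(3) shows that $\sigma^-(w')$ does not fix $\ell$. It must then act on $\ell$ by $-1$, and therefore $\sigma^-(w)$ acts by $-\sigma_1(-1)$.
\end{proof}

\section{Cusp forms over finite fields}\label{sec:finite}

Now let $F$ be finite of odd order and let $X=\Theta$. To prove Theorem \ref{main}, it remains to specify the types and to prove Proposition \ref{summary}(3).

\subsection{Harish-Chandra series}\label{sec:HC}

Take $K_M=M$, let $\tau_M$ be an irreducible cuspidal representation of $M$, and let $N$ be its stabilizer in $N_G(\bM)$. Let $\mathscr D$ be the set of root hyperplanes in $\mathscr A=X_*(\bA)\otimes\mathbb R$. Each chamber $c$ determines a parabolic subgroup $K_c$ with Levi factor $M$, and $\tau_c$ is the inflation of $\tau_M$.

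Properties (T1) and (T2) follow from the root group decompositions. For (T2), take $P=K_c$. Properties (T3) and (T4) are the theorem of Howlett and Lehrer \cite{HL}. (See also \cite[Chapter 10]{Car}.)

To match their reflections with our relevant hyperplanes, work in the Levi subgroup attached to a root hyperplane. If $\tau_M$ induces irreducibly to this subgroup, then $e_ce_{c'}e_c$ is a scalar. Otherwise, it is proportional to the square of the nontrivial standard generator. That square is a scalar exactly when the parameter of the generator is $1$.

\subsection{$\theta$-split parabolic subgroups}

\begin{lemma}\label{stablelevi}
Suppose $K_c=MU$, $f\in\cS_c$ and $f(\theta)\ne0$. Then some $U$-conjugate of $\theta$ preserves $\bM$.
\end{lemma}

\begin{proof}
Let ${\bf B}$ be a Borel $F$-subgroup of ${\bf MU}$. The number of maximal $F$-tori in ${\bf B}\cap\theta({\bf B})$ is a power of $|F|$. It is odd, so $\theta$ preserves one of these tori. Conjugating $\theta$ by an element of $U$, we may assume that this torus lies in $\bM$.

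Then $M\cap\theta(U)$ is the unipotent radical of the parabolic subgroup $M\cap\theta(MU)$ of $M$. Let $v\in M\cap\theta(U)$. The commutator of $v$ and $\theta(v)$ lies in $U\cap\theta(U)$, so the coset $v\,\theta(v)\,(U\cap\theta(U))$ is $\theta$-stable. It has odd cardinality, and therefore contains an element of $G^\theta$.

This element lies in $vU$. Since $f$ is invariant under it, $f(\theta)$ is fixed by $\tilde\tau_M(v)\otimes1$. Cuspidality of $\tau_M$ now forces $M\cap\theta(U)=1$. So every root of $\bM$ is a root of $\theta(\bM)$, and the two groups are equal.
\end{proof}

\begin{proposition}
Let $\pi\subseteq\cS$ be irreducible and contain $\tau$. Then $\pi\subseteq\cS_\cusp$ if and only if, for all $c$, the elements of $\pi_c$ are supported in $K_cY$.
\end{proposition}

\begin{proof}
Assume the condition on supports, and let $Q$ be a proper $\theta$-split parabolic subgroup. By uniqueness of cuspidal support, $\pi^{U_Q}$ is spanned by the translates by $g$ of the $\tau_c$-isotypic subspaces of $\pi$, where $gK_cg^{-1}\subseteq Q$. Such a translate is supported in $gK_cY$. Every involution in $gK_cY$ preserves all parabolic subgroups containing $gK_cg^{-1}$, whereas $\theta(Q)\ne Q$. So all elements of $\pi^{U_Q}$ vanish at $\theta$, as required.

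Conversely, assume $\pi\subseteq\cS_\cusp$. Let $f\in\pi_c$ and $K_c=MU$. By Lemma \ref{stablelevi}, it suffices to prove that $f(\theta)=0$ when $\theta(\bM)=\bM$ and $\theta\notin Y$.

Choose a cocharacter $\lambda$ of $\bA$ in $c$ such that $\mu=\lambda-\theta\lambda$ is not central in $\bG$. The parabolic subgroup $Q$ defined by $\mu$ is proper and $\theta$-split. Let $c'$ be the chamber that contains $j\mu+\lambda$ for large $j$, and write $K_{c'}=MU'$. Then $U_Q\subseteq U'$.

We claim that $U\subseteq G^\theta U'$. Let $R=U\cap\theta(U)$. If $\alpha$ is a root in $U$ but not in $U'$, then $\alpha(\mu)<0$, so $\alpha(\theta\lambda)>\alpha(\lambda)>0$. Hence $U=R\,(U\cap U')$.

Write $R=R_-R_0R_+$ according to the sign of the roots on $\mu$. Then $R_0R_+\subseteq U'$. The involution $\theta$ preserves $R_0$ and exchanges $R_-$ with $R_+$. So $R^\theta\cap R_0R_+=R_0^\theta$. In odd characteristic, the fixed group of an involution of a connected unipotent group is smooth and connected. Counting dimensions in the Lie algebra therefore gives $|R^\theta|=|R_-|\,|R_0^\theta|$. It follows that $R=R^\theta R_0R_+$, which proves the claim.

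By Lemma \ref{walls}(4), we can write $f=e_cf'$ with $f'\in\pi_{c'}$. Thus $f$ is the average of the translates $uf'$ over $u\in U$. By the claim, each of these takes the value $f'(\theta)$ at $\theta$. But $f'$ is $U_Q$-invariant and lies in $E\otimes\cS_\cusp$, so $f'(\theta)=0$.
\end{proof}

This completes the proof of Theorem \ref{main} in the finite field case.

\end{document}
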